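\documentclass[12pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{conjecture}{Conjecture}
\newtheorem{question}[conjecture]{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\TT{\mathbb{T}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\M{\mathscr{M}}
\def\one{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\lap}{\lessapprox}

\title{A polynomial gain for the largest $(k,\ell)$-sum-free subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for all integers $k>\ell\geq1$ there is $c>0$ such that, when $N$ is large, every set of $N$ positive integers has a $(k,\ell)$-sum-free subset of size at least $N/(k+\ell)+N^c$. This confirms a conjecture of Jing and Wu for every pair $(k,\ell)$. For ordinary sum-free sets it gives $N/3+N^c$, where the best previous bound was $N/3+c\sqrt{\log N}$.
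\end{abstract}

\maketitle

\section{Introduction}

How large a sum-free subset must a set of $N$ positive integers contain? The question goes back to Erd\H os \cite{Erdos}, and it has a natural version with more variables. For integers $k>\ell\geq1$, call a set \emph{$(k,\ell)$-sum-free} if the equation $x_1+\dots+x_k=y_1+\dots+y_\ell$ has no solution in it, and put
\[
\M_{(k,\ell)}(N)=\min_{\substack{A\subseteq\ZZ^{>0}\\|A|=N}}\ \max_{\substack{S\subseteq A\\S\text{ is }(k,\ell)\text{-sum-free}}}|S|.
\]
Erd\H os proved that $\M_{(2,1)}(N)\geq N/3$. Alon and Kleitman \cite{AK} obtained $(N+1)/3$, and Bourgain \cite{Bourgain} obtained $(N+2)/3$. The first unbounded gain, of order $\log\log N$, is due to Bedert \cite{Bedert}, and Han and Zhong \cite{HZ} have recently raised it to order $\sqrt{\log N}$. From above, Eberhard, Green, and Manners \cite{EGM} showed that the gain is $o(N)$, and Zhang \cite{Zhang} showed that it is $O(N/\log N)$.

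For general pairs, Jing and Wu \cite{JW} proved that $\M_{(k,\ell)}(N)=N/(k+\ell)+o(N)$, extending the case $\ell=1$ due to Eberhard \cite{Eberhard}. What remains of their Conjecture~2 is the following.

\begin{conjecture}[Jing--Wu]\label{conj}
For all $k>\ell\geq1$, we have $\M_{(k,\ell)}(N)-N/(k+\ell)\to\infty$ as $N\to\infty$.
\end{conjecture}

A gain of order $\log N/\log\log N$ is known for $(3,1)$ by \cite{Bourgain}, for $(3m,m)$ and $(5m,m)$ by \cite{JW}, and for $(4m,2m)$ by \cite{JW2}. As far as we know, no larger gain was known for any pair. We prove the conjecture for all pairs, with a power of $N$.

\begin{theorem}\label{thm:main}
Let $k>\ell\geq1$. There is $c=c(k,\ell)>0$ such that the following hold for all sufficiently large $N$.\medskip

\noindent\emph{(i)} For every set $A$ of $N$ positive integers, there are a $(k,\ell)$-sum-free open interval $\Omega\subseteq\RR/\ZZ$ of length $1/(k+\ell)$ and a real number $x$ such that
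\[
|\{a\in A: ax\in\Omega\}|\geq\frac{N}{k+\ell}+N^c.
\]

\noindent\emph{(ii)} We have $\displaystyle\M_{(k,\ell)}(N)\geq\frac{N}{k+\ell}+N^c$.
\end{theorem}

Statement (i) also settles the analytic form of the conjecture \cite[Conjecture~3]{JW2}. Both statements follow from the next theorem, where $\|x\|$ is the distance from $x$ to $\ZZ$.

\begin{theorem}\label{thm:alpha}
Let $\alpha\in(0,1/2)$ be rational. There is $c=c(\alpha)>0$ such that, for $N$ sufficiently large and every set $A$ of $N$ positive integers,
\[
\max_{x\in\RR}|\{a\in A:\|ax\|>\alpha\}|\geq(1-2\alpha)N+N^c.
\]
\end{theorem}

The starting point is the averaging used by Alon and Kleitman. Take $\alpha=1/3$ and a prime $p\equiv2\pmod3$, and suppose that $A$ contains $N_p$ multiples of $p$. The mean of the count above over $x=1/p,\dots,(p-1)/p$ is $\frac{p+1}{3(p-1)}(N-N_p)$. So we gain about $N/p$ unless $N_p$ is nearly $2N/p$ or more, which is twice the expected value. On the other hand, we show that if the gain is small then, modulo a typical prime, almost all of the $\ell^1$ mass of the Fourier transform of $A$ lies on few frequencies. Some nonzero frequencies must then be large, and dividing them by auxiliary primes leads to a contradiction.

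Several tools come from earlier work. The Fourier formulation is Bourgain's. The use of Rudin's inequality to pass to a model with small elements, and the decomposition into sets of small doubling, appear in \cite{Bedert}. The inequality $|\wh{\one_B}|\leq|\wh{\one_B}|*|\wh{\one_B}|$ is used as in Bedert's paper on the Chowla cosine problem \cite{BedertChowla}. Bourgain's M\"obius sieve needs multiplicative Fourier coefficients, which most $\alpha$ do not provide, and Sections 3 and 5 supply a replacement for it.

\subsection*{Overview}
Section 2 fixes notation and deduces Theorem~\ref{thm:main} from Theorem~\ref{thm:alpha}. Section 3 studies the Dirichlet series attached to an interval. In Section 4 we replace a hypothetical counterexample by one whose elements are at most $\exp(N^{o(1)})$. Section 5 shows that its Fourier transform is concentrated in $L^2$, and Section 6 turns this into $\ell^1$ concentration modulo primes. Theorem~\ref{thm:alpha} is proved in Section 7, and Section 8 lists what remains open.

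\section{Preliminaries}

\subsection{Additive combinatorics}
Write $\TT=\RR/\ZZ$ and $e(x)=e^{2\pi ix}$. Implied constants may depend on $\alpha$ and on parameters that are fixed independently of $N$, and $N$ is always large. We write $X\lap Y$ for $X\leq N^{o(1)}Y$. A set is \emph{dissociated} if its subset sums are distinct. We use the prime number theorem in progressions to a fixed modulus, and the following three results, for which see \cite{TV}.

\begin{lemma}[Rudin]\label{lem:rudin}
If $\Delta\subseteq\ZZ$ is finite and dissociated, $s\geq2$ and $|c_m|\leq1$, then $\|\sum_{m\in\Delta}c_me(mx)\|_{L^s(\TT)}\ll\sqrt{s|\Delta|}$, with an absolute constant.
\end{lemma}

\begin{lemma}[Balog--Szemer\'edi--Gowers, Pl\"unnecke--Ruzsa]\label{lem:bsg}
Let $L\geq2$. If a finite set $B\subseteq\ZZ$ has at least $|B|^3/L$ solutions to $x_1+x_2=x_3+x_4$, then there is $B'\subseteq B$ with $|B'|\geq L^{-O(1)}|B|$ and $|3B'-3B'|\leq L^{O(1)}|B'|$. Here $3B'=B'+B'+B'$.
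\end{lemma}

\begin{lemma}[Esseen]\label{lem:esseen}
A random vector $Y\in\RR^n$ lies in a given cube of side $\eta$ with probability $\ll_n\eta^n\int_{|\xi|\leq1/\eta}|\EE e^{i\xi\cdot Y}|\,d\xi$.
\end{lemma}

\subsection{Intervals in the torus}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:alpha}]
Take $\alpha=\ell/(k+\ell)$. As in \cite{JW}, consider the intervals
\[
\Omega_t=\Big\{\frac{t+u}{k-\ell}:\alpha<u<1-\alpha\Big\}\subseteq\TT,\qquad t=0,\dots,k-\ell-1,
\]
of length $1/(k+\ell)$. A sum of $k$ numbers from $(\alpha,1-\alpha)$ minus a sum of $\ell$ such numbers lies in $(0,k-\ell)$, so each $\Omega_t$ is $(k,\ell)$-sum-free. If $\|ax\|>\alpha$, then $ax/(k-\ell)$ lies in some $\Omega_t$. Since $1-2\alpha=(k-\ell)/(k+\ell)$, the pigeonhole principle gives (i) after decreasing $c$. The set counted in (i) is $(k,\ell)$-sum-free, which gives (ii).
\end{proof}

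From now on $\alpha$ is fixed, $q\geq3$ is its denominator, and $b(n)=\sin(2\pi\alpha n)$. The function $b$ is odd and has period $q$. Put
\[
\phi(x)=\frac\pi2\big(\one_{\|x\|\leq\alpha}-2\alpha\big),\qquad F_A(x)=\sum_{a\in A}\phi(ax),\qquad\kappa=\phi(0)>0.
\]
Whenever $\|x\|\neq\alpha$ we have
\begin{equation}\label{eq:series}
\phi(x)=\sum_{n\geq1}\frac{b(n)}n\cos(2\pi nx).
\end{equation}
We assume for a contradiction that Theorem~\ref{thm:alpha} fails. Then there is a sequence of sets $A$, with $|A|=N\to\infty$, such that
\begin{equation}\label{eq:hyp}
F_A(x)\geq-N^{o(1)}\quad\text{for all }x\in\TT.
\end{equation}
All asymptotic notation refers to this sequence. Since $F_A$ has mean zero, \eqref{eq:hyp} implies $\|F_A\|_1\lap1$.

\subsection{Multiplicative convolution}
We shall need to divide frequencies, so we work with functions $u\in\ell^2(\QQ)$. The Fourier transform $\wh u$ lives on the compact dual of the discrete group $\QQ$, with its Haar probability measure. If $u$ is supported on $\ZZ$, we identify $\wh u$ with $\sum_mu(m)e(mx)$ on $\TT$, and this preserves all $L^s$ norms. The Wiener norm $\|u\|_W=\|\wh u\|_1$ is invariant under dilation by nonzero rationals, and
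\[
\|u\|_\infty\leq\|u\|_W\leq\|u\|_2,\qquad\|uv\|_W\leq\|u\|_W\|v\|_W.
\]

Let $z=(z_p)$ range over a product of unit circles indexed by the primes. For $r\in\QQ^{>0}$ put $z^r=\prod_pz_p^{v_p(r)}$. A \emph{multiplier} is an absolutely convergent series $\Theta=\sum_r\Theta_rz^r$. We write $[\Theta]_s$ for the $\ell^s$ norm of its coefficients, and let it act by
\[
\Theta u(m)=\sum_r\Theta_ru(m/r).
\]
Products of multipliers act by composition. By the triangle inequality and Plancherel's theorem,
\[
\|\Theta u\|_W\leq[\Theta]_1\|u\|_W,\qquad\|\Theta u\|_2\leq[\Theta]_2\|u\|_1,\qquad\|\Theta u\|_2\leq\sup|\Theta|\cdot\|u\|_2 .
\]
For a finite nonempty $B\subseteq\ZZ^{>0}$, let $\PP_B$ be the probability measure $|B|^{-1}|\sum_{a\in B}z^a|^2dz$. Then
\begin{equation}\label{eq:spectral}
\|\Theta\one_B\|_2^2=|B|\int|\Theta|^2\,d\PP_B.
\end{equation}

Our main objects are
\[
D=\sum_{n:\ p\mid n\Rightarrow p\leq N^4}\frac{b(n)}nz^n,\qquad f=\one_{A\cup(-A)},\qquad g=Df.
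\]
Mertens' estimate gives $[D]_1\ll\log N$, and \eqref{eq:series} gives $\|\wh g-2F_A\|_2\leq2/N$. So as long as $\|F_A\|_1\lap1$, we have
\begin{equation}\label{eq:g}
\|g\|_\infty\leq\|g\|_W\lap1,\qquad\|g\|_1\lap N,\qquad\|g\|_2\lap N^{1/2}.
\end{equation}

\section{The Dirichlet series of an interval}

In general $D$ has zeros, so it cannot be inverted. In this section we show that it is rarely small with respect to the measures $\PP_B$.

Let $\chi$ range over the $d=\varphi(q)/2$ odd characters modulo $q$, and put
\[
b_\chi(n)=\frac1{\varphi(q)}\sum_{r\in(\ZZ/q\ZZ)^\times}\overline{\chi(r)}\,b(rn).
\]
Then $b=\sum_\chi b_\chi$, and $b_\chi(nn')=b_\chi(n)\chi(n')$ when $(n',q)=1$. Let $\mathcal Q$ be the set of positive integers all of whose prime factors divide $q$, and let $w=(z_p)_{p\mid q}$. We obtain
\begin{equation}\label{eq:D}
D=\sum_\chi E_\chi(w)e^{Y_\chi},\quad E_\chi(w)=\sum_{n\in\mathcal Q}\frac{b_\chi(n)}nw^n,\quad Y_\chi=-\sum_{p\leq N^4}\log\Big(1-\frac{\chi(p)z_p}p\Big).
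\end{equation}
The vector $Y=(Y_\chi)\in\CC^d$ does not involve $w$, and $|Y_\chi|\leq\log\log N+O(1)$. The same factorization of $\sum b(n)n^{-s}$ gives, as $s\to1^+$, that $\kappa=\sum_\chi E_\chi(\one)L(1,\chi)$, where $\one=(1,\dots,1)$. Hence we can fix an odd character $\chi_1$ such that
\[
E:=E_{\chi_1}\quad\text{satisfies}\quad E(\one)\neq0.
\]

For $\xi\in\CC^d$ consider the unimodular multiplier
\[
U_\xi=\exp\Big(i\operatorname{Re}\sum_\chi\xi_\chi Y_\chi\Big)=\prod_{p\leq N^4}U_{\xi,p}(z_p).
\]
Put $\Lambda=\log N\log\log N$. Call a multiplier \emph{$\eps$-short} if it equals $U'+U''$ with $[U']_1\leq N^\eps$ and $[U'']_2\leq N^{-4}$.

\begin{lemma}\label{lem:U}
\emph{(i)} There is $c_0>0$ such that, if $|\xi|$ exceeds a large constant and $|\xi|\leq N$, then for every $y\geq2|\xi|$,
\[
\Big[\prod_{p\leq y}U_{\xi,p}\Big]_\infty\leq\exp(-c_0|\xi|/\log|\xi|).
\]

\noindent\emph{(ii)} For every $\eps>0$ there is $\beta>0$ such that $U_\xi$ is $\eps$-short whenever $|\xi|\leq\beta\Lambda$.\smallskip

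\noindent\emph{(iii)} For all $\eps,C_0>0$ there is $C_1\geq2C_0$ such that $\prod_{p>C_1\Lambda}U_{\xi,p}$ is $\eps$-short whenever $|\xi|\leq C_0\Lambda$.
\end{lemma}

\begin{proof}
The factors involve different variables, so their norms $[\,\cdot\,]_s$ multiply. Also $[U_{\xi,p}]_\infty\leq1$.

By orthogonality there is a reduced class $r$ with $|\xi|\leq|\sum_\chi\xi_\chi\chi(r)|\leq\sqrt d\,|\xi|$. For a prime $p\equiv r\pmod q$ in $[|\xi|,2|\xi|]$ we have
\[
U_{\xi,p}(z)=e^{i\operatorname{Re}(\lambda z)}+O(1/|\xi|),\qquad\text{where }1/2\leq|\lambda|\leq\sqrt d.
\]
The function $e^{i\operatorname{Re}(\lambda z)}$ is unimodular and is not a monomial. By compactness, its Fourier coefficients are bounded away from $1$ in modulus, uniformly in such $\lambda$. There are $\gg|\xi|/\log|\xi|$ of these primes, and (i) follows.

Let $\theta=\min(\eps,1)/11$. A multiplier with $[U]_{1+\theta}^{1+\theta}\leq N^\theta$ is $\eps$-short: let $U'$ consist of the terms with coefficient at least $N^{-10}$ in modulus. The derivative of $U_{\xi,p}$ along the circle is $O(|\xi|/p)$. By Cauchy--Schwarz, its nonconstant coefficients have $\ell^1$ norm $O(|\xi|/p)$, so
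\[
[U_{\xi,p}]_{1+\theta}^{1+\theta}\leq1+O\big((|\xi|/p)^{1+\theta}\big).
\]
Suppose that $|\xi|\leq t$ with $t$ large. The sum of the logarithms of these bounds is $O_\theta(t/\log t)$ over all $p$, and it is $O_\theta((t/y)^\theta t/\log t)$ over $p>y$ when $y\geq t$. Since $\Lambda/\log\Lambda\sim\log N$, this gives (ii) and (iii).
\end{proof}

\begin{lemma}\label{lem:ball}
Let $B\subseteq\ZZ^{>0}$ with $1\leq|B|\leq N$, and let $N^{-1/2}\leq\eta\leq1$. Then
\[
\PP_B\big(|D|\leq\eta^2,\ |E(w)|\geq\eta\big)\leq\eta^2(\log N)^{O(1)}.
\]
\end{lemma}

\begin{proof}
Condition on a value of $w$ with $|E(w)|\geq\eta$. The other variables then have density $|G|^2$, where $G$ has at most $N$ monomials and $[G]_2=1$. Thus
\[
\Big|\int U_\xi|G|^2\Big|\leq\min\big(1,[U_\xi]_\infty[G]_1^2\big)\leq\min(1,N[U_\xi]_\infty).
\]
By Lemma~\ref{lem:U}(i), the integral of the right side over $|\xi|\leq N$ is at most $(\log N)^{O(1)}$. Partition $\CC^d$ into cubes of side $\eta^2$. By Lemma~\ref{lem:esseen}, each contains $Y$ with probability at most $\eta^{4d}(\log N)^{O(1)}$.

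It remains to count the cubes compatible with $|D|\leq\eta^2$. There are at most $\eta^{-4(d-1)}(\log N)^{O(1)}$ choices for the coordinates $\chi\neq\chi_1$. Given these, \eqref{eq:D} determines $e^{Y_{\chi_1}}$ up to $O(\eta\log N)$, and hence determines $Y_{\chi_1}$ modulo $2\pi i$ up to $O(\eta\log^2N)$. This leaves at most $\eta^{-2}(\log N)^{O(1)}$ choices for the last coordinate.
\end{proof}

\begin{corollary}\label{cor:ball}
There are constants $C,c_1>0$ such that the following hold for every $B\subseteq\ZZ^{>0}$ with $1\leq|B|\leq N$.\smallskip

\noindent\emph{(i)} We have $\|D\one_B\|_2\geq(\log N)^{-C}|B|^{1/2}$.\smallskip

\noindent\emph{(ii)} If $\log\max B\lap1$, then $\PP_B(|D|\leq\eta)\lap\eta^{c_1}$ for $1/N\leq\eta\leq1$.
\end{corollary}

\begin{proof}
Take a fixed function $0\leq\psi(w)\leq1$ with nonnegative Fourier coefficients and positive mean, supported where $|E(w)|\geq|E(\one)|/2$. The self-convolution of the indicator of a small symmetric neighbourhood of $\one$ will do. The Fourier coefficients of $\PP_B$ are nonnegative, so $\int\psi\,d\PP_B\geq\int\psi\,dw\gg1$. Lemma~\ref{lem:ball}, with $\eta$ a large negative power of $\log N$, now shows that $\PP_B(|D|>\eta^2)\gg1$. So (i) follows from \eqref{eq:spectral}.

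In (ii), the density of $w$ under $\PP_B$ is
\[
\frac1{|B|}\sum_{(n',q)=1}\Big|\sum_{n\in\mathcal Q,\ nn'\in B}w^n\Big|^2\leq|\mathcal Q\cap[1,\max B]|\lap1.
\]
Since $b_{\chi_1}$ is periodic, $E$ is a nonzero polynomial divided by a polynomial with no zeros on the torus. By the standard sublevel estimate for a fixed nonzero polynomial, $\{|E|<\eta^{1/2}\}$ has Haar measure $O(\eta^{c_1})$ for some $c_1\in(0,1)$. On the complement we apply Lemma~\ref{lem:ball} with $\eta^{1/2}$.
\end{proof}

\section{A model with small elements}

To work modulo primes, we need the relevant integers to have few prime factors. The next proposition plays the role of the dense model in \cite{Bedert}.

\begin{proposition}\label{prop:model}
Assume \eqref{eq:hyp}. Then $A$ can be replaced by another set of $N$ positive integers, again denoted by $A$, with the following properties.\smallskip

\noindent\emph{(a)} $\|F_A\|_1\lap1$.

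\noindent\emph{(b)} $F_A(t/p)\geq-N^{o(1)}$ for all primes $q<p\leq N$ and all $t\in\ZZ$.

\noindent\emph{(c)} $T:=\max A$ satisfies $\log T\lap1$.
\end{proposition}

\begin{proof}
Let $\sigma=(\log N)^{-C}$ be as in Corollary~\ref{cor:ball}(i), let $Z=N^4$, and let
\[
S=\{m\in\ZZ^{>0}:|g(m)|\geq\sigma^2(\log N)^{-2}\}.
\]
Take $s=\log N$, with conjugate exponent $s'$. By \eqref{eq:g}, $\|\wh g\|_{s'}\leq\|\wh g\|_1^{1/s'}\|\wh g\|_\infty^{1/s}\lap1$. For dissociated $\Delta\subseteq S$, H\"older's inequality and Lemma~\ref{lem:rudin} give $\sum_{m\in\Delta}|g(m)|\lap|\Delta|^{1/2}$, so $|\Delta|\lap1$. In particular $S$ meets $\lap1$ dyadic intervals, because points taken from alternate dyadic intervals are dissociated.\medskip

\noindent\emph{Step 1: $A$ meets $\lap1$ dyadic intervals.}
Fix $a\in A$ and put $A_i=A\cap[aZ^{-i},aZ^i]$. Since $1\leq|A_i|\leq N$, there is $i\leq(\log N)^{O(1)}$ with $|A_{i+1}\setminus A_i|\leq\sigma^2(\log N)^{-4}|A_i|$. Let $I=[aZ^{-i},aZ^{i+1}]$ and $u=D\one_{A_i}$. Only the terms of $D$ with $n>Z$ contribute to $u$ outside $I$, or to $D\one_{A\setminus A_{i+1}}$ inside $I$. Therefore
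\[
\|g\one_I-u\|_2\leq[D]_1|A_{i+1}\setminus A_i|^{1/2}+2NZ^{-1/2}\leq\tfrac12\|u\|_2,
\]
and so $\langle g\one_I,u\rangle\geq\frac12\sigma^2|A_i|$. As $\|u\|_1\ll|A_i|\log N$, the interval $I$ meets $S$. Thus every element of $A$ is within $(\log N)^{O(1)}$ dyadic intervals of an element of $S$.\medskip

\noindent\emph{Step 2: few generators.}
Note that $b(1)>0$. If $a\in A$ and $a/n\notin A$ for all $2\leq n\leq Z$, then $|g(a)-b(1)|\leq N/Z$, so $a\in S$. Starting from any $a\in A$, we can therefore reach $S$ by repeatedly dividing by integers in $[2,Z]$ while staying in $A$. By Step 1 this takes $\lap1$ divisions.

Let $\delta=(\delta_1,\dots,\delta_r)$ list a maximal dissociated subset of $S$, so that $r\lap1$. Every element of $S$ is a combination of the $\delta_i$ with coefficients in $\{0,\pm1\}$. Hence each $a\in A$ equals $v_a\cdot\delta$ for some $v_a\in\ZZ^r$ with $\|v_a\|_1\leq M$, where $\log M\lap1$.\medskip

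\noindent\emph{Step 3: changing the generators.}
Put $\eta=1/(MN^3)$ and $L=\lceil\eta^{-3}\rceil$. Let $V\subseteq\RR^r$ be the subspace orthogonal to all $v\in\ZZ^r\cap[-L,L]^r$ with $v\cdot\delta=0$. The function $\Phi(y)=\prod_i\cos^{2L}(\pi y_i)$ has nonnegative Fourier coefficients, supported in $[-L,L]^r$, and its mean is at least $(2L+1)^{-r}$. So for $y\in V$,
\[
\int_\TT\Phi(x\delta-y)\,dx\geq(2L+1)^{-r}>e^{-1/\eta}.
\]
But $\Phi\leq e^{-1/\eta}$ as soon as one coordinate is at distance at least $\eta$ from $\ZZ$. Hence for every $y\in V$ there is $x$ such that
\begin{equation}\label{eq:kronecker}
\|ax-v_a\cdot y\|<N^{-3}\quad\text{for all }a\in A.
\end{equation}

By Cramer's rule, $V$ has a basis of integer vectors with entries at most $r!L^r$ in modulus. Consider the $N^2$ linear forms $v_a\cdot y$ and $(v_a\pm v_{a'})\cdot y$, where $a<a'$. Their product does not vanish at $\delta\in V$. It is therefore nonzero at some combination $y_0$ of the basis vectors with coefficients in $\{0,\dots,N^2\}$. The set $A'=\{|v_a\cdot y_0|:a\in A\}$ consists of $N$ positive integers and satisfies (c).

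Apply \eqref{eq:kronecker} with $y=\theta y_0$. By \eqref{eq:hyp}, we get $F_{A'}(\theta)=F_A(x)\geq-N^{o(1)}$ provided that $\big|\|a'\theta\|-\alpha\big|\geq N^{-3}$ for all $a'\in A'$. This condition holds at the points in (b). It also holds outside a set of measure $4N^{-2}$, which gives (a), since $F_{A'}$ has mean zero and $|F_{A'}|\ll N$.
\end{proof}

For the rest of the proof we use only (a), (b) and (c). The functions $f$ and $g$ now refer to the new set, and \eqref{eq:g} still holds.

\section{Concentration on the torus}

Put $H=|\wh f|$. For $\eps>0$ write
\[
H_\eps^-=H\one_{\{H<N^{1-\eps}\}},\qquad H_\eps^+=H-H_\eps^-.
\]
Since $\|H\|_2^2=2N$, we have $\|H_\eps^+\|_1\leq2N^\eps$. This section proves the following.

\begin{proposition}\label{prop:L2}
For every $\eps>0$ there is $\gamma>0$ such that $\|H_\eps^-\|_2\leq N^{1/2-\gamma}$.
\end{proposition}

When $\alpha=1/3$, Bourgain's sieve gives $\|H\|_1\ll\|F_A\|_1\log N$ (see \cite{Bourgain} or \cite[Section~4]{Bedert}), and the proposition follows at once. A reader interested only in sum-free sets can go on to Section 6.

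\subsection{Large values of $g$ in multiplicative cosets}
We first show that the large values of $g$ cannot accumulate in a multiplicative group of rank $O(\log N)$. Bounding additive energy by splitting according to $p$-adic valuations is an idea of Chang \cite{Chang}. We need a form of it in which each split saves an arbitrarily large constant. For a finitely supported probability measure $\nu$ on $\ZZ$, let $\mathcal E_j(\nu)=\int_\TT|\wh\nu|^{2j}$.

\begin{lemma}\label{lem:mix}
Let $j\geq4$, and let $P>1$ be a power of a prime $p>j$. Suppose that $\nu_0$ is supported on $P\ZZ$, and that $x+y\notin P\ZZ$ for all $x,y$ in the support of $\nu_1$. Then, with an absolute constant,
\[
\mathcal E_j\big(\tfrac34\nu_0+\tfrac14\nu_1\big)\ll j^{-1/4}M,\qquad\text{where }M=\max\big(\mathcal E_j(\nu_0),\mathcal E_j(\nu_1)\big).
\]
\end{lemma}

\begin{proof}
The left side is the expectation of
\[
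I(a,a')=\int\wh{\nu_0}^{\,j-a}\,\overline{\wh{\nu_0}}^{\,j-a'}\,\wh{\nu_1}^{\,a}\,\overline{\wh{\nu_1}}^{\,a'},
\]
where $a,a'$ are independent binomial variables with parameters $(j,1/4)$. We have $0\leq I(a,a')\leq M$ by H\"older's inequality. With probability $1-O(1/j)$, the sum $n=a+a'$ lies in $[j/4,j]$. Fix such an $n$. The conditional probability of a value $a$ is
\[
\binom na\binom{2j-n}{j-a}\Big/\binom{2j}j\ll2^{-n}\binom na.
\]
So it suffices to show that $\EE_J\,I(|J|,n-|J|)^2\ll j^{-1/2}M^2$ for a uniformly random set $J\subseteq\{1,\dots,n\}$.

Let $\Pi$ be the projection onto the frequencies in $P\ZZ$. In $I(a,a')$ we may apply $\Pi$ to the product of the last two factors. Cauchy--Schwarz then gives
\[
I(a,n-a)^2\leq M\int|\wh{\nu_0}|^{2j-2n}\,\Big|\Pi\Big(\wh{\nu_1}^{\,a}\,\overline{\wh{\nu_1}}^{\,n-a}\Big)\Big|^2.
\]
Take independent $x_1,\dots,x_j,y_1,\dots,y_j$, with law $\nu_1$ for indices at most $n$ and law $\nu_0$ otherwise. For any $J$ of size $a$, the last integral is the probability that
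\[
\sum_{i\leq j}x_i=\sum_{i\leq j}y_i\qquad\text{and}\qquad\sum_{i\in J}(x_i+y_i)\equiv\sum_{i\leq n}y_i\pmod P.
\]
The first event does not involve $J$, and it has probability $I(n,n)\leq M$. Now fix the $x_i,y_i$ and let $J$ be random. The residues $u_i=x_i+y_i$, $i\leq n$, are nonzero modulo $P$. By Fourier inversion and H\"older's inequality, the second event has probability at most
\[
\max_{i\leq n}\frac1P\sum_{t\bmod P}|\cos(\pi tu_i/P)|^n\ll n^{-1/2}+p^{-1}\ll j^{-1/2}.\qedhere
\]
\end{proof}

For $\gamma>0$ let $g_\gamma=g\one_{\{|g|\geq N^{-\gamma}\}}$. By \eqref{eq:g},
\begin{equation}\label{eq:ggamma}
\|g-g_\gamma\|_2^2\leq N^{-\gamma}\|g\|_1\lap N^{1-\gamma}.
\end{equation}

\begin{lemma}\label{lem:cluster}
For all $C,\delta>0$ there is $\gamma>0$ with the following property. If $\Gamma\leq\QQ^{>0}$ is generated by at most $C\log N$ primes, then every coset $m\Gamma$ contains at most $N^\delta$ points of the support of $g_\gamma$.
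\end{lemma}

\begin{proof}
Fix $\eta\in(0,1/4)$ with $(1-2\eta)^{C\log N}\geq N^{-\delta/3}$. Let $j$ be a large constant, let $\lambda=O(j^{-1/4})$ be the factor in Lemma~\ref{lem:mix}, and put $\gamma=1/(2j)$.

We claim the following, for integers $r,h\geq0$. Let $X\subseteq\ZZ\setminus\{0\}$ be a finite subset of a coset of a group generated by $r$ primes larger than $j$, and suppose that $(1-2\eta)^r|X|\geq(2/\eta)^h$. Then $X$ supports a probability measure $\nu$ with $\mathcal E_j(\nu)\leq\lambda^h$.

We use induction on $r+h$. The case $h=0$ is trivial. If $h\geq1$ then $|X|>1$, so $r\geq1$; let $p$ be one of the primes. If $v_p$ is constant on at least $(1-2\eta)|X|$ elements, pass to those elements and replace $r$ by $r-1$. Otherwise let $P$ be the largest power of $p$ that divides at least $\eta|X|$ elements. Then $X\cap P\ZZ$ and $X\setminus P\ZZ$ both have size at least $\eta|X|$. At least half of $X\setminus P\ZZ$ has residues modulo $P$ in one of $(0,P/2)$ and $(-P/2,0)$. Apply the claim with $h-1$ to this part and to $X\cap P\ZZ$, and then apply Lemma~\ref{lem:mix}. This proves the claim.

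Suppose now that a coset contains more than $N^\delta$ points of the support. These are nonzero integers of modulus at most $N^2T$, since $|g(m)|\leq NT/|m|$. By Proposition~\ref{prop:model}(c), we can fix their valuations at the primes up to $j$ and keep $N^{\delta-o(1)}$ of them. The claim then applies with $h=\lfloor\delta\log N/(2\log(2/\eta))\rfloor$. If $j$ is large in terms of $C$ and $\delta$, it gives $\mathcal E_j(\nu)\leq N^{-4}$. By \eqref{eq:g}, the Fourier transform of $g^2$ has $L^1$ norm $\lap1$ and supremum $\lap N$. So H\"older's inequality yields
\[
N^{-1/j}\leq\sum_m\nu(m)g(m)^2\lap N^{1/(2j)}\mathcal E_j(\nu)^{1/(2j)}\leq N^{-3/(2j)},
\]
a contradiction.
\end{proof}

\subsection{An approximate inverse}

\begin{lemma}\label{lem:disperse}
For every $\beta>0$ there is $\gamma\in(0,1)$ such that $\|U_\xi g_\gamma\|_\infty\leq N^{-\gamma}$ whenever $\beta\Lambda\leq|\xi|\leq N$.
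\end{lemma}

\begin{proof}
Let $C_0$ be a large constant. If $|\xi|\geq C_0\Lambda$, then $[U_\xi]_\infty\leq N^{-3}$ by Lemma~\ref{lem:U}(i), and the bound on $\|g\|_1$ suffices.

Otherwise, put $\delta=\min(c_0\beta/4,1)$, and take $C_1$ from Lemma~\ref{lem:U}(iii) with $\eps=\delta$. Then $U_\xi=(U'+U'')U^\flat$, where $U^\flat=\prod_{p\leq C_1\Lambda}U_{\xi,p}$ and
\[
[U']_1\leq N^\delta,\qquad[U'']_2\leq N^{-4},\qquad[U^\flat]_\infty\leq N^{-3\delta}.
\]
The multiplier $U^\flat$ involves $O(\log N)$ primes. For sufficiently small $\gamma<\delta$, Lemma~\ref{lem:cluster} shows that the sum defining $U^\flat g_\gamma(m)$ has at most $N^\delta$ nonzero terms. Hence $\|U'U^\flat g_\gamma\|_\infty\lap N^{-\delta}$. Finally $\|U^\flat U''g_\gamma\|_2\leq N^{-4}\|g\|_1\leq N^{-2}$.
\end{proof}

\begin{lemma}\label{lem:inverse}
For every $\eps>0$ there is $\gamma>0$ such that $f=u+v+v'$ on $\QQ$, where
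\[
\|u\|_W\leq N^\eps,\quad\|u\|_2\leq N^{1/2+\eps},\quad\|v\|_\infty\leq N^{-\gamma},\quad\|v'\|_2\leq N^{1/2-\gamma}.
\]
\end{lemma}

\begin{proof}
Take $\beta$ from Lemma~\ref{lem:U}(ii) with $\eps/2$. By \eqref{eq:g}, we have $\|U_\xi g\|_W\lap N^{\eps/2}$ for $|\xi|\leq\beta\Lambda$. Let $\gamma_1$ be given by Lemma~\ref{lem:disperse} for this $\beta$. For a small fixed $\tau>0$, put
\[
\Theta=\frac{\overline D}{|D|^2+N^{-4\tau}}.
\]
Then $0\leq1-\Theta D\leq1$ everywhere, and $1-\Theta D\leq N^{-2\tau}$ where $|D|\geq N^{-\tau}$. By \eqref{eq:spectral} and Corollary~\ref{cor:ball}(ii),
\begin{equation}\label{eq:reg}
\|f-\Theta g\|_2^2\lap N^{1-4\tau}+N^{1-c_1\tau}.
\end{equation}

Formula \eqref{eq:D} expresses $\Theta$ as a smooth function of $w$ and $Y\in\CC^d$. Multiply this function by a smooth cutoff in $Y$, with bounded derivatives, that equals $1$ on all attainable values of $Y$ and is supported in $\{\max_\chi|Y_\chi|\leq\log\log N+O(1)\}$. The derivatives of the product of any fixed order $i$ are $\lap N^{O_i(\tau)}$, and its support has volume $\lap1$. Fourier inversion in $(w,Y)$ therefore gives
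\[
\Theta=\int w^rU_\xi\,d\lambda(r,\xi),\qquad\int(1+|\xi|)\,d|\lambda|\lap N^{C_2\tau}.
\]
Here $w^r$ ranges over the Laurent monomials in $w$, $\lambda$ is a complex measure, and $C_2$ depends only on $\alpha$. Choose $\tau\in(0,1)$ with $C_2\tau\leq\min(\eps,\gamma_1)/4$, and set
\[
u=\int_{|\xi|\leq\beta\Lambda}w^rU_\xi g\,d\lambda,\qquad v=\int_{\beta\Lambda<|\xi|\leq N}w^rU_\xi g_{\gamma_1}\,d\lambda.
\]
Each $w^r$ acts as a dilation, and each $U_\xi$ preserves the $\ell^2$ norm. So $u$ satisfies the required bounds, and $\|v\|_\infty\lap N^{-3\gamma_1/4}$. The range $|\xi|>N$ has $|\lambda|$-measure $\lap N^{-3/4}$. Together with \eqref{eq:ggamma}, this gives $\|\Theta g-u-v\|_2\lap N^{1/2-\gamma_1/4}$. The bound on $v'=f-u-v$ now follows from \eqref{eq:reg}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:L2}]
Define the real even function $\psi\in\ell^2(\ZZ)$ by $\wh\psi=\wh f\,\one_{\{H<N^{1-\eps}\}}$. Put $\psi_1=f\psi$ and $V=\psi_1*\psi_1*\psi_1$. Since $\|\psi_1\|_2\leq\|\psi\|_2\ll N^{1/2}$ and $\|\psi_1\|_1\ll N$, we have
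\[
\|V\|_\infty\leq\|V\|_W\ll N^2,\qquad\|V\|_2\ll N^{5/2}.
\]
Apply Lemma~\ref{lem:inverse} with $\eps/2$. For some $\gamma_1>0$ we get
\begin{align*}
\|\wh{\psi_1}\|_4^4=\langle\psi,fV\rangle&\leq\|\wh\psi\|_\infty\|u\|_W\|V\|_W+\|\psi\|_2\big(\|v\|_\infty\|V\|_2+\|v'\|_2\|V\|_\infty\big)\\
&\ll N^{3-\gamma_1}.
\end{align*}
Now apply the lemma again, with $\gamma_1/8$ in place of $\eps$. The new $u$ satisfies $\|\wh u\|_{4/3}\leq\|u\|_W^{1/2}\|u\|_2^{1/2}\leq N^{1/4+\gamma_1/8}$. So for some $\gamma_2>0$,
\[
\|H_\eps^-\|_2^2=\langle f,\psi_1\rangle\leq\|\wh u\|_{4/3}\|\wh{\psi_1}\|_4+O(N^{1-\gamma_2})\ll N^{1-\gamma_1/8}+N^{1-\gamma_2}.\qedhere
\]
\end{proof}

\section{Concentration modulo primes}

Proposition~\ref{prop:L2} with $\eps=1/4$ gives a constant $\rho\in(0,1/4)$ such that $\|H\|_1\leq N^{1/2-\rho}$. Put $Q=N^\rho$, and let $\mathcal P$ be the set of primes $p\equiv-1\pmod q$ in $[Q,2Q]$. For a function $G$ on $\TT$, define
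\[
\Sigma(G)=\frac1{|\mathcal P|}\sum_{p\in\mathcal P}\ \sum_{t\bmod p}G(t/p).
\]
As in Gallagher's larger sieve \cite{Gallagher}, we estimate $\Sigma$ by counting prime divisors.

\begin{lemma}\label{lem:sample}
Let $G_1,G_2\in L^2(\TT)$ be nonnegative, where $G_1$ is Lipschitz and $\|G_1'\|_2\leq4\pi T\|G_1\|_2$. Then
\[
\Sigma(G_1*G_2)\lap Q\|G_1\|_1\|G_2\|_1+\|G_1\|_2\|G_2\|_2.
\]
\end{lemma}

\begin{proof}
We have $\Sigma(G_1*G_2)=\sum_m\wh{G_1}(m)\wh{G_2}(m)\omega(m)$, where $\omega(m)=|\mathcal P|^{-1}\sum_{p\in\mathcal P,\,p\mid m}p\leq2Q$. The term $m=0$ gives the first term of the bound. If $0<|m|\leq T^2$, then $m$ has $\lap1$ prime factors, so $\omega(m)\lap1$ and Cauchy--Schwarz applies. Finally, the coefficients of $G_1$ with $|m|>T^2$ have $\ell^2$ norm at most $2\|G_1\|_2/T$, and $Q\leq T$.
\end{proof}

\begin{proposition}\label{prop:modp}
We have $\Sigma(H)\lap N$. Moreover, for every $\eps>0$ there is $\gamma>0$ such that $\Sigma(H_\eps^-)\leq N^{1-\gamma}$.
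\end{proposition}

\begin{proof}
Since $f=f^2$, we have $H\leq H*H$ everywhere. Lemma~\ref{lem:sample} applies with $G_1=H$, and this gives the first assertion.

Let $\eps_1$ be a small absolute multiple of $\min(\eps,1)$. Let $\gamma_1$ be given by Proposition~\ref{prop:L2} for $\eps_1$, and put $\eps_2=\min(\eps_1,\gamma_1)$. Write $H^\pm=H_{\eps_2}^\pm$ and $G=H^+*H^+$. Then $H\leq2H*H^-+G$, so
\begin{equation}\label{eq:split}
H_\eps^-\leq2H*H^-+\min(G,N^{1-\eps})\leq2H*H^-+N^{(1-\eps)/2}G^{1/2}.
\end{equation}
By Lemma~\ref{lem:sample} and Proposition~\ref{prop:L2}, $\Sigma(H*H^-)\lap N^{1-\rho}+N^{1-\gamma_2}$ for some $\gamma_2>0$. In view of \eqref{eq:split}, it is enough to prove that
\begin{equation}\label{eq:half}
\Sigma(G^{1/2})\leq N^{1/2+O(\eps_1)},
\end{equation}
with an absolute constant in the exponent.

Let $B\subseteq A\cup(-A)$ with $|B|\geq\frac12N^{1-\eps_2}$. Then
\[
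|B|\leq\int H|\wh{\one_B}|\leq N^{1/2-\gamma_1}|B|^{1/2}+\|H_{\eps_1}^+\|_{4/3}\|\wh{\one_B}\|_4.
\]
The first term on the right is $o(|B|)$, and $\|H_{\eps_1}^+\|_{4/3}\ll N^{1/4+\eps_1/2}$. Hence $\|\wh{\one_B}\|_4^4\gg N^{-3\eps_1}|B|^3$. Applying Lemma~\ref{lem:bsg} repeatedly, we find at most $N^{O(\eps_1)}$ disjoint sets $B_i\subseteq A\cup(-A)$, with $|3B_i-3B_i|\leq N^{O(\eps_1)}|B_i|$, that leave fewer than $\frac12N^{1-\eps_2}$ elements uncovered.

Put $R_i=|\wh{\one_{B_i}}|^2/|B_i|$ and $G_i=H^+*R_i$. Where $H^+\neq0$ we have $H\leq2\sum_i|\wh{\one_{B_i}}|$. So by Cauchy--Schwarz,
\[
H^+\leq N^{\eps_2-1}(H^+)^2\leq8N^{\eps_2}\sum_iR_i,\qquad\text{whence}\qquad G^{1/2}\leq N^{O(\eps_1)}\sum_iG_i^{1/2}.
\]

We now use a Nikol'skii inequality. If $\Phi\geq0$ is a trigonometric polynomial with at most $M$ frequencies, then $\|\Phi\|_\infty\leq M\int\Phi\leq M\|\Phi\|_\infty^{1/2}\int\Phi^{1/2}$, and so $\Phi(0)^{1/2}\leq M\int\Phi^{1/2}$. Take $\Phi(y)=G_i(x-y)R_i(y)^2$, whose frequencies lie in $3B_i-3B_i$. Since $R_i(0)=|B_i|$, we obtain
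\[
G_i(x)^{1/2}\leq N^{O(\eps_1)}\big(R_i*G_i^{1/2}\big)(x)\quad\text{for all }x\in\TT.
\]
Here $\|R_i\|_1=1$, $\|R_i\|_2^2\leq2N$, and $\|G_i^{1/2}\|_2^2=\|H^+\|_1\leq2N^{\eps_1}$. Lemma~\ref{lem:sample} gives $\Sigma(G_i^{1/2})\leq N^{1/2+O(\eps_1)}$, and summing over $i$ proves \eqref{eq:half}.
\end{proof}

\section{Lower bounds}

\begin{proof}[Proof of Theorem~\ref{thm:alpha}]
Let $\eps_1=\rho/20$, and let $\gamma_1\leq\rho/10$ be given for it by Proposition~\ref{prop:modp}. Let $\eps_2=\gamma_1/2$, with corresponding exponent $\gamma_2$. For $p\in\mathcal P$, define a real function on $\ZZ/p\ZZ$ by
\[
h(t)=\wh f(t/p)\quad(t\neq0),\qquad h(0)=0,
\]
and let $S_i=\{t:|h(t)|\geq N^{1-\eps_i}\}$. By Proposition~\ref{prop:modp} and Markov's inequality, we can fix $p$ so that
\begin{equation}\label{eq:h}
\|h\|_1=\sum_t|h(t)|\lap N,\qquad|S_i|\lap N^{\eps_i},\qquad\sum_{t\notin S_i}|h(t)|\ll N^{1-\gamma_i}\quad(i=1,2).
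\end{equation}
For $r\in(\ZZ/q\ZZ)^\times$ and $t\neq0$, put
\[
P_r(t)=\sum_{n\geq1}\frac{b(rn)}nh(nt).
\]
The sequence $b(rn)h(nt)$ has period $pq$, and it has mean zero by the Chinese remainder theorem. Its partial sums are therefore at most $q\|h\|_1$ in modulus. By partial summation, for $Z\geq1$,
\begin{equation}\label{eq:tail}
P_r(t)=\sum_{n\leq Z}\frac{b(rn)}nh(nt)+O(\|h\|_1/Z).
\end{equation}
\smallskip

\noindent\emph{Step 1: the sum of $h$ is large.}
Since $p\equiv-1\pmod q$, we have $b(pn)=-b(n)$. Separating the multiples of $p$ in \eqref{eq:series} gives $2F_A(t/p)=P_1(t)-2\kappa N/p$. So Proposition~\ref{prop:model}(b) implies
\begin{equation}\label{eq:positive}
P_1(t)\geq\kappa N/p>0\quad\text{for all }t\neq0.
\end{equation}
On the other hand, $\sum_{t\neq0}P_1(t)=\kappa(1+1/p)\sum_th(t)$. Hence
\begin{equation}\label{eq:mass}
\sum_th(t)\geq N/2.
\end{equation}
\smallskip

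\noindent\emph{Step 2: every $P_r$ is small.}
Let $R=Q^{1/10}$, so that $N^{\eps_1}=R^{1/2}$ and $N/R\leq N^{1-\gamma_1}$. Fix $r$ and $t\neq0$, and let $s$ range over the primes in $[R,2R]$ with $s\equiv r\pmod q$. Apply \eqref{eq:positive} at $t/s\in\ZZ/p\ZZ$. Truncate the series at $R^2$, and use \eqref{eq:tail} once more on the terms with $s\mid n$. This gives
\begin{equation}\label{eq:aux}
0\leq P_1(t/s)\leq\frac{P_r(t)}s+\sum_{n\leq R^2,\ s\nmid n}|h(nt/s)|+O(\|h\|_1/R^2).
\end{equation}
The residues $nt/s$ occurring here are distinct for distinct pairs $(n,s)$. Indeed, $ns'\equiv n's\pmod p$ forces $ns'=n's$ because $2R^3<p$, and then $s=s'$ because $s\nmid n$.

Discard the at most $|S_1|\lap R^{1/2}$ primes $s$ for which one of these residues lies in $S_1$. The remaining primes have $\sum1/s\gg1/\log N$. Summing \eqref{eq:aux} over them and using \eqref{eq:h}, we get $P_r(t)\geq-N^{1-\gamma_1+o(1)}$. This holds for every $r$, and $P_{-r}=-P_r$. Therefore
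\begin{equation}\label{eq:Psmall}
|P_r(t)|\lap N^{1-\gamma_1}\quad\text{for all $r$ and all }t\neq0.
\end{equation}
\smallskip

\noindent\emph{Step 3: sieving.}
The function $P(t)=\sum_nb_{\chi_1}(n)h(nt)/n$ is a fixed linear combination of the $P_r(t)$, so it also satisfies the bound in \eqref{eq:Psmall}. Let $\mu$ be the M\"obius function. Truncating $P(mt)$ at $R^2/m$ by \eqref{eq:tail}, we find
\[
\sum_{m\leq R}\frac{\mu(m)\chi_1(m)}mP(mt)=\sum_{n\leq R^2}\frac{h(nt)}n\sum_{m\mid n,\ m\leq R}\mu(m)\chi_1(m)b_{\chi_1}(n/m)+O(\|h\|_1/R).
\]
For $n\leq R$, the inner sum is $b_{\chi_1}(n)$ if $n\in\mathcal Q$, and zero otherwise. The terms with $R<n\leq R^2$ contribute $\lap\|h\|_1/R$, by the divisor bound and because $R^2<p$. Let $J=\mathcal Q\cap[1,R]$. We have shown that
\[
h^*(t):=\sum_{n\in J}\frac{b_{\chi_1}(n)}nh(nt)\qquad\text{satisfies}\qquad\|h^*\|_\infty\lap N^{1-\gamma_1}.
\]

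Let $S$ be the set of $t$ such that $nt\in S_2$ for some $n\in J$. We have $|J|\lap1$, so $|S|\lap N^{\gamma_1/2}$. Using \eqref{eq:h} and $\sum_{n\in\mathcal Q}1/n\ll1$, we obtain
\[
\sum_t|h^*(t)|\leq|S|\,\|h^*\|_\infty+\sum_{t\notin S}|h^*(t)|\lap N^{1-\gamma_1/2}+N^{1-\gamma_2}.
\]
However, $\sum_th^*(t)=(E(\one)+o(1))\sum_th(t)$, and this has modulus $\gg N$ by \eqref{eq:mass} and the choice of $\chi_1$. This contradiction proves the theorem.
\end{proof}

\section{Concluding Remarks}

Combining Theorem~\ref{thm:main} with the upper bound of Zhang \cite{Zhang}, we have for large $N$
\[
N^c\leq\M_{(2,1)}(N)-\frac N3\ll\frac N{\log N}.
\]
We have not determined the true order of the gain, for this or any other pair. The exponent produced by our proof is very small, and we have not computed it. The most basic remaining problem is whether a power of $N$ is the right scale.

\begin{question}
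Given $k>\ell\geq1$, is there $c'>0$ such that $\M_{(k,\ell)}(N)\leq N/(k+\ell)+O(N^{1-c'})$?
\end{question}

The periodicity of $b$ was used in Sections 3 and 7, so the proof is limited to rational $\alpha$. This is all that $(k,\ell)$-sum-free sets require, but the statement of Theorem~\ref{thm:alpha} makes sense more generally.

\begin{question}
Does Theorem~\ref{thm:alpha} hold for irrational $\alpha\in(0,1/2)$?
\end{question}

\end{document}
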